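\documentclass{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\Inf}{\mathbf{Inf}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\ncl}{\operatorname{ncl}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\spn}{\operatorname{span}_{\Q}}
\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\Sa}[1]{\mathscr{#1}}

\begin{document}
\title{An o-minimal expansion of $(\Q,+,<)$ with a pole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $(\Q,<)$ carries a real closed field structure which remains o-minimal when the usual addition is adjoined.
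So some o-minimal expansion of $(\Q,+,<)$ defines a bijection between a bounded and an unbounded interval.
This answers a question recorded by Miller, to which a negative answer was expected.
The same holds for every nontrivial countable divisible archimedean ordered abelian group.
The expansion is induced by a character from $\Q$ to a one-dimensional group definable in an o-minimal expansion of the real field.
The group is built from a solution of $E(s+1)=e^{E(s)}$.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
We construct o-minimal expansions of $(\Q,+,<)$ which are not linear at infinity.
A \textbf{pole} in an expansion of an ordered group is a definable unary function which maps a bounded set onto an unbounded set.
Wilkie~\cite{W05} showed that $(\Q,+,<)$ has a proper o-minimal expansion.
It has remained open whether such an expansion can have a pole.
Miller~\cite{Mi} records this question and reports that the answer is widely believed to be negative.
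We show that it is positive.

\begin{thm}
\label{thm:main}
Let $(A,+,<)$ be a nontrivial countable divisible archimedean ordered abelian group, for example $(\Q,+,<)$.
There are binary operations $\boxplus,\boxtimes$ on $A$ such that
\begin{enumerate}
\item $(A,\boxplus,\boxtimes,<)$ is a real closed ordered field, and
\item $(A,+,<,\boxplus,\boxtimes)$ is o-minimal, has a pole, and defines a unary function which is not eventually affine.
\end{enumerate}
There are continuum many such structures, no two of which are interdefinable.
\end{thm}

\noindent
The construction resembles Walsberg's dp-minimal expansions of $(\Z,+)$~\cite{Wa}.
He maps $\Z$ by a character onto a dense subgroup of a semialgebraic circle group and pulls back the field structure.
The pullback is tame because, by the Mordell-Lang theorem, the group law accounts for all algebraic relations on the image.
We replace the circle group by a group homeomorphic to $\R$.
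To obtain o-minimality we arrange that the image of the character is the set of \emph{all} points of the group over an elementary substructure.
We construct the group and the substitute for Mordell-Lang at the same time.
\medskip

\noindent
A \textbf{superexponential} is a smooth function $E:\R_{>0}\to\R$ such that
\[ E'>0,\qquad E(1)=0,\qquad E(s+1)=e^{E(s)}. \]
Such an $E$ is a bijection.
We write $L$ for its inverse and set $x\oplus y:=E(L(x)+L(y))$.
Theorem~\ref{thm:main} is a quick consequence of Theorem~\ref{thm:real}.

\begin{thm}
\label{thm:real}
Let $A$ be a countable $\Q$-subspace of $\R$ containing $1$, and let $c_0\in\R$.
There is a superexponential $E$ such that $(\R,+,\times,<,\oplus)$ is o-minimal and $E(A_{>0})$ is an elementary substructure containing $c_0$.
\end{thm}

\noindent
The proof has three parts.
The first is a criterion which derives both conclusions from a bound on the number of orders of magnitude among nonsingular solutions of systems of equations.
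The second is the construction of an $E$ whose derivatives satisfy an inequality of unlikely intersection type off $A$.
The third passes from this inequality to the required bound.
\medskip

\noindent
Several ideas are borrowed.
Obtaining an o-minimal structure on $\Q$ by fusing a group with a field is due to Wilkie~\cite{W05}, and our inequality has the form of the predimension in Hrushovski's fusion~\cite{Hr}.
Le Gal~\cite{LG} derived o-minimality from transcendence of the derivatives of a generic smooth function.
Playing nonsingular systems against a valuation inequality goes back to~\cite{W96}, and approximating definable sets by iterated limits goes back to~\cite{W99}.
The Baire category arguments in Section~\ref{section:criterion} are adapted from Miller and Speissegger~\cite{MS}.
The asymptotic calculations in Section~\ref{section:skies} are in the spirit of Boshernitzan~\cite{Bo}.
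\medskip

\noindent
Sections~\ref{section:conventions} and~\ref{section:prelim} fix notation and collect the results we quote, and Section~\ref{section:survey} reviews earlier work on the problem.
The three parts of the proof are in Sections~\ref{section:criterion}, \ref{section:construction}, and~\ref{section:skies}.
In Section~\ref{section:examples} we deduce the two theorems.
In Section~\ref{section:question} we show that countability cannot be dropped and ask what can replace it.

\section{Conventions and notation}
\label{section:conventions}
\noindent
``Smooth'' means $C^\infty$.
We write $\cl(Y)$ for the closure of $Y$, $Y_x$ for the fiber of $Y$ over $x$, $\|x\|$ for the euclidean norm, and $\log_i$ for the $i$th iterate of $\log$.
\medskip

\noindent
Let $\R^*$ be a $(2^{\aleph_0})^+$-saturated elementary extension of the structure on $\R$ with all relations.
A real function and its extension to $\R^*$ have the same name.
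\textbf{Internal} means definable in $\R^*$ with parameters, and \textbf{transfer} is an appeal to elementarity.
Let $\Fin$ be the convex hull of $\R$ in $\R^*$, let $\Inf$ be its maximal ideal, and let $\st:\Fin\to\R$ be the standard part map.
For $X\subseteq\R^*$ put $\st X:=\st(X\cap\Fin)$.
Let $v$ be the valuation on $\R^*$ with valuation ring $\Fin$.
Its value group is a $\Q$-vector space.
\medskip

\noindent
Two positive infinite elements of $\R^*$ lie in the same \textbf{sky} if each is bounded above by the value at the other of some nondecreasing function $\R\to\R$.
(The term is from Puritz~\cite{Pu}.)
Skies are convex, and by saturation there is no largest sky.
The sky of $y$ contains $y+\Fin$, $y^2$, $e^y$, $\log y$, and $L(y)$ for the inverse $L$ of any superexponential.
\medskip

\noindent
\textbf{In Sections~\ref{section:construction}--\ref{section:examples}, $A$ is a countable $\Q$-subspace of $\R$ containing $1$.}
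For $S\subseteq\R^*$ we let $\ld(S)$ be the dimension of $(A+\spn S)/A$.
The letters $A$, $F$, and $K$ always denote sets of real numbers, never their extensions to $\R^*$.

\section{Preliminaries}
\label{section:prelim}

\subsection{Rank}
Let $\Sa R_0:=(\R,+,\times,<,\exp|_{[0,1]})$.
This structure is o-minimal and polynomially bounded with field of exponents $\Q$~\cite{D86}.
We regard $\R^*$ as an elementary extension of $\Sa R_0$.
\textbf{The definable closure $\dcl$, its rank $\rk$, and independence always refer to $\Sa R_0$.}
The restrictions of $\exp$ to $(-n,n)$ and of $\log$ to $(1/n,n)$ are $\Sa R_0$-definable without parameters.
So a $\dcl$-closed subset of $\R$ is closed under $\exp$ and $\log$.
\medskip

\noindent
Fact~\ref{fact:wilkie} is a case of the Wilkie inequality~\cite[Section 5]{D97}.

\begin{fact}
\label{fact:wilkie}
If $M\subseteq\R^*$ is $\dcl$-closed and of finite rank then
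\[ \rk(M)\geq\rk(\st M)+\dim_\Q v(M^\times). \]
\end{fact}

\noindent
Fact~\ref{fact:d} restates the fact that a derivation compatible with $\Sa R_0$ may be prescribed freely on a $\dcl$-basis, see~\cite[Section 2]{FK}.
One takes $\Omega$ to be the dual of the space of such derivations.

\begin{fact}
\label{fact:d}
There are an $\R^*$-vector space $\Omega$ and a map $d:\R^*\to\Omega$ such that:
\begin{enumerate}
\item $d(f(a))=\sum_i\partial_if(a)\,da_i$ whenever $f$ is a $C^1$ function on an open set, $f$ is $\Sa R_0$-definable without parameters, and $a$ is in the domain of its extension,
\item the span of $dX$ has dimension $\rk(X)$ for every $X\subseteq\R^*$.
\end{enumerate}
So if $W$ is a subspace of $\Omega$ then $\{y:dy\in W\}$ is $\dcl$-closed of rank at most $\dim W$.
\end{fact}

\subsection{Divided differences}
For $t_0\leq\dots\leq t_j$ the divided difference $f[t_0,\dots,t_j]$ is $f^{(j)}(t_0)/j!$ if $t_0=t_j$, and is $(f[t_1,\dots,t_j]-f[t_0,\dots,t_{j-1}])/(t_j-t_0)$ otherwise.
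It equals $f^{(j)}(\xi)/j!$ for some $\xi\in[t_0,t_j]$, see~\cite{dB}.
Transfer gives Fact~\ref{fact:dd}.

\begin{fact}
\label{fact:dd}
Let $f$ be an internal smooth function on an interval, $T$ a finite subset of this interval, and $(n_t)_{t\in T}$ positive integers.
Let $M$ be a subfield of $\R^*$ which contains $t-t'$ and $f^{(j)}(t)$ for all $t,t'\in T$ and $j<n_t$.
Then for each $j<\sum_tn_t$ there is $\xi\in[\min T,\max T]$ with $f^{(j)}(\xi)\in M$.
\end{fact}

\subsection{Generalized gradients}
Let $g:\R^n\to\R$ be locally Lipschitz.
The Clarke gradient $\partial g(x)$ is the convex hull of the set of limits of $\nabla g(x_i)$, where $x_i\to x$ and $g$ is differentiable at each $x_i$.
See~\cite[Section 2.1, Theorems 2.3.9 and 2.5.1]{Cl} for Fact~\ref{fact:clarke}.

\begin{fact}
\label{fact:clarke}
Let $g,g_0,\dots,g_p$ be locally Lipschitz.
\begin{enumerate}
\item Each $\partial g(x)$ is nonempty and compact, and $\partial g$ has closed graph.
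\item If $g(x')\geq g(x)+\xi\cdot(x'-x)+o(\|x'-x\|)$ as $x'\to x$ then $\xi\in\partial g(x)$.
\item If $g=g_0(g_1,\dots,g_p)$ then $\partial g(x)$ lies in the convex hull of the vectors $\sum_i\eta_i\xi_i$ with $\eta\in\partial g_0(g_1(x),\dots,g_p(x))$ and $\xi_i\in\partial g_i(x)$.
\end{enumerate}
\end{fact}

\section{What is known about o-minimal expansions of $(\Q,+,<)$}
\label{section:survey}
\noindent
The results of this section are not used in the proofs of Theorems~\ref{thm:main} and~\ref{thm:real}.
The starting point is a theorem of Laskowski and Steinhorn~\cite[Theorem 2.10]{LS}.

\begin{fact}
\label{fact:ls}
If $H$ is a subgroup of $(\R,+)$ containing $1$ then every o-minimal expansion of $(H,+,<)$ is an elementary substructure of an o-minimal expansion of $(\R,+,<)$.
\end{fact}

\noindent
Wilkie~\cite{W05} answered a question from~\cite{LS} by constructing a proper o-minimal expansion of $(\Q,+,<)$.
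Simon and Walsberg~\cite{SW} relate the wider class of dp-minimal expansions to dense pairs.
By Edmundo~\cite{Ed}, an o-minimal expansion of an ordered group has a pole if and only if it defines a real closed field with the same domain and order, if and only if it is not eventually linear.
Fact~\ref{fact:miller} is proved in~\cite{Mi}, where it is described as folklore.

\begin{fact}
\label{fact:miller}
If some o-minimal expansion of $(\Q,+,<)$ has a pole then some o-minimal expansion of the real field is not exponentially bounded.
\end{fact}

\noindent
So fast growth must appear in any proof of Theorem~\ref{thm:main}.
In our structure $x\oplus x$ outgrows every iterate of $\exp$.
Boshernitzan~\cite{Bo} and Padgett~\cite{Pa} constructed Hardy fields containing transexponential germs, and Fu~\cite{Fu} gives a conditional approach to o-minimality for the inverse of an analytic superexponential.
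Fast growth alone does not yield Theorem~\ref{thm:main}.
We also have to control every definable real number, including those given by limits at infinity.
\medskip

\noindent
The preprint~\cite{CD} states that every unary function $f$ definable in an o-minimal expansion of $(\Q,+,<)$ is eventually affine.
This is incompatible with Theorem~\ref{thm:main}.
The argument given there bounds the number of rationals $x$ of height at most $t$ in an interval by the Pila-Wilkie bound for points of height at most $t$ on the graph of $f$.
That step requires control of the height of $f(x)$, which is not available.
The later note~\cite{Mi} treats the question as open.

\section{A criterion for o-minimality}
\label{section:criterion}
\noindent
Let $K$ be a subfield of $\R$.
Let $\Cal F$ be a collection of smooth functions $\R^n\to\R$, for varying $n$, which contains the polynomials over $K$ and is closed under composition and partial differentiation.
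For $a\in(\R^*)^m$ let $\ncl(a)$ be the set of coordinates of all $x\in(\R^*)^n$, for all $n$, such that
\[ \Phi(a,x)=0\quad\text{and}\quad\det\frac{\partial\Phi}{\partial x}(a,x)\neq0 \]
for some $n$-tuple $\Phi$ from $\Cal F$.
Any finitely many elements of $\ncl(a)$ are coordinates of a single such $x$.
The set $\ncl(a)$ is a field which contains the coordinates of $a$ and is closed under $\Cal F$.

\begin{thm}
\label{thm:criterion}
Suppose that for all $m$ and all $a\in(\R^*)^m$:
\begin{enumerate}
\item[(H1)] $\ncl(a)$ meets at most $m$ skies, and
\item[(H2)] if $\ncl(a)$ meets exactly $m$ skies then $\st\ncl(a)\subseteq K$.
\end{enumerate}
Then $(\R,+,\times,<,\Cal F)$ is o-minimal and $K$ is an elementary substructure.
\end{thm}

\noindent
We assume (H1) and (H2) for the rest of this section.
We pass from nonsingular solutions to critical values, then to iterated minima and their limits, and finally to all definable sets.

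\subsection{Critical values}

\begin{lem}
\label{lem:critical}
Let $G:\R^m\times\R^n\to\R$ be in $\Cal F$, let $a\in(\R^*)^m$, and let $Z$ be the set of critical values of $G(a,\cdot)$.
Then $Z$ meets at most $m+n+1$ skies.
If $a_1,\dots,a_m$ lie in distinct skies then $\st Z\subseteq K$.
\end{lem}

\begin{proof}
We first work over $\R$.
Let $g:\R^n\to\R$ be smooth, $u_0$ a critical point of $g$, and $\eta>0$.
We claim that for all large $s$ and all $b$ with $\|b\|\leq1$ the function
\[ \psi(u):=s\|\nabla g(u)\|^2+\|u-b\|^2 \]
has a critical point $u$ with $|g(u)-g(u_0)|<\eta$.
By Sard's theorem there are regular values $c_-<g(u_0)<c_+$ of $g$ within $\eta$ of $g(u_0)$.
We have $\psi(u_0)\leq(\|u_0\|+1)^2$, so $\psi>\psi(u_0)$ off the closed ball of radius $\|u_0\|+2$.
On the part of $g^{-1}\{c_-,c_+\}$ in this ball $\|\nabla g\|$ is bounded away from zero.
So for large $s$ the minimum of $\psi$ on $g^{-1}[c_-,c_+]$ is attained in the open set $g^{-1}(c_-,c_+)$.
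This proves the claim.
The critical points of $\psi$ are the solutions of
\begin{equation}
\label{eq:morse}
u+\tfrac{s}{2}\nabla\big(\|\nabla g\|^2\big)(u)=b.
\end{equation}

\noindent
Now let $g:=G(a,\cdot)$ and $c_1,\dots,c_N\in Z$.
Transfer the claim with $\eta$ infinitesimal.
Take $s$ large enough for each $c_i$, and in a sky above all the $a_j$.
Take $\beta_1,\dots,\beta_n$ in distinct skies above that of $s$.
By Sard's theorem and transfer, the left side of~\eqref{eq:morse} has a regular value $b$ with $\beta_j<1/b_j<2\beta_j$ for all $j$.
All solutions of~\eqref{eq:morse} are then nonsingular.
So each $c_i$ is infinitely close to an element of $\ncl(a,s,b)$, and the first assertion follows from (H1).
If $a_1,\dots,a_m$ lie in distinct skies then $\ncl(a,s,b)$ meets $m+n+1$ skies, and the second assertion follows from (H2).
\end{proof}

\noindent
\textbf{Minimization} is the operation taking $g(x,y)$ to $\min_{|y|\leq1}g(x,y)$, where $y$ is a single variable.
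Let $\Cal M$ be the closure of $\Cal F$ under composition and minimization.
Its members are locally Lipschitz.
Say that $G(x,u)$ in $\Cal F$ \textbf{represents} a locally Lipschitz $g(x)$ if for all $x$ and all $\xi\in\partial g(x)$ there is $u$ such that
\begin{equation}
\label{eq:rep}
G(x,u)=g(x),\qquad\nabla_xG(x,u)=\xi,\qquad\nabla_uG(x,u)=0.
\end{equation}
In that case $g(x)$ is always a critical value of $G(x,\cdot)$.

\begin{lem}
\label{lem:rep}
Every member of $\Cal M$ is represented by a member of $\Cal F$.
\end{lem}

\begin{proof}
Say that $G$ weakly represents $g:\R^n\to\R$ if each $\partial g(x)$ lies in the convex hull of the $\xi$ for which~\eqref{eq:rep} has a solution.
Then, by Carath\'eodory's theorem, $g$ is represented by
\[ G(x,u_0)+\sum_{i=1}^n\mu_i\big(G(x,u_i)-G(x,u_0)\big), \]
with auxiliary variables $u_0,\dots,u_n,\mu_1,\dots,\mu_n$.
Members of $\Cal F$ represent themselves.
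If $G_i$ represents $g_i$ for $i\leq p$, then Fact~\ref{fact:clarke}(3) shows that $g_0(g_1,\dots,g_p)$ is weakly represented by $G_0(G_1(x,u_1),\dots,G_p(x,u_p),u_0)$.
\medskip

\noindent
Suppose that $g$ is represented and $h(x)=\min_{|y|\leq1}g(x,y)$.
Let $G(x,y,u)$ represent $\tilde g(x,y):=g(x,(3y-y^3)/2)$.
This cubic maps both $[-1,1]$ and $[-2,2]$ onto $[-1,1]$.
So $\tilde g(x,y)\geq h(x)$ for $|y|\leq2$, with equality for some $y\in[-1,1]$.
If $h$ is differentiable at $x$ then $(\nabla h(x),0)\in\partial\tilde g(x,y)$ for such a $y$, by Fact~\ref{fact:clarke}(2).
Now let $x$ be arbitrary and let $\xi$ be a limit of gradients of $h$ at points tending to $x$.
By Fact~\ref{fact:clarke}(1) and compactness of $[-1,1]$ there is $y$ with $\tilde g(x,y)=h(x)$ and $(\xi,0)\in\partial\tilde g(x,y)$.
So $G$ weakly represents $h$, with auxiliary variables $(y,u)$.
\end{proof}

\subsection{Limits}
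Let $\kk$ be either $K$ or $\R$.
Let $\Cal C_{\kk,0}$ consist of the functions $g(p,\cdot)$ with $g\in\Cal M$ and $p$ a tuple from $\kk$.
Let $\Cal C_{\kk,r+1}$ consist of the locally uniform limits $\lim_{t\to+\infty}f(\cdot,t)$ with $f\in\Cal C_{\kk,r}$.
By induction these classes increase with $r$, consist of continuous functions, and are closed under composition and minimization.
Let $\Cal C_\kk$ be their union.

\begin{lem}
\label{lem:approx}
For each $f\in\Cal C_{\kk,r}$ there are $g\in\Cal M$ and a tuple $p$ from $\kk$ with the following property.
For every positive infinite $H$ there are $t_1,\dots,t_r$ in distinct skies above that of $H$ such that $|f(x)-g(p,x,t)|<1/H$ whenever $\|x\|\leq H$.
\end{lem}

\begin{proof}
The case $r=0$ is trivial.
Suppose $f=\lim f_1(\cdot,t_1)$ with $f_1\in\Cal C_{\kk,r-1}$.
By transfer there is $t_1$ in a sky above that of $H$ such that $|f(x)-f_1(x,t_1)|<1/(2H)$ for $\|x\|\leq H$.
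Apply induction to $f_1$, with $2t_1$ in place of $H$.
\end{proof}

\begin{lem}
\label{lem:unary}
Let $f:\R\to\R$.
\begin{enumerate}
\item If $f\in\Cal C_K$ then $f(K)\subseteq K$.
\item If $f\in\Cal C_\R$ then the zero set of $f$ or its complement is bounded above.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $c\in K$.
Lemma~\ref{lem:approx} gives $f(c)=\st g(p,c,t)$, with $p$ from $K$ and the $t_i$ in distinct skies.
If $G$ represents $g$ then $G(p,c,\cdot,\cdot)$ is in $\Cal F$ and $g(p,c,t)$ is a critical value of $G(p,c,t,\cdot)$.
Apply Lemma~\ref{lem:critical}.
\medskip

\noindent
(2) We may assume $f\geq0$.
Take $g,p$ as in Lemma~\ref{lem:approx}.
The function
\[ h(p,s,t,y,z):=\max\{x-sg(p,x,t):x\text{ is between }y\text{ and }z\} \]
is in $\Cal M$.
Let $G(p,s,t,y,z,u)$ represent it.
Suppose that neither set is bounded above and fix $N$.
By transfer there are positive infinite $y_i<x_i<z_i$, for $1\leq i\leq N$, such that $f(x_i)=0$, $f(y_i)>0$, $f(z_i)>0$, and the sky of $z_i$ is below that of $y_{i+1}$.
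Take $s>z_N$ such that all $sf(y_i)$ and $sf(z_i)$ exceed $z_N+1$.
Take $t$ as in Lemma~\ref{lem:approx} for $H=s$.
\medskip

\noindent
On $[y_i,z_i]$ the function $x-sg(p,x,t)$ is within $1$ of $x-sf(x)$.
So it is negative at both endpoints, and its maximum $c_i$ lies in $[x_i-1,z_i+1]$.
Hence $h$ does not depend on its last two variables on a neighbourhood of $(p,s,t,y_i,z_i)$.
The last two coordinates of any element of $\partial h$ at this point therefore vanish.
By~\eqref{eq:rep} and transfer, $c_i$ is a critical value of $(y,z,u)\mapsto G(p,s,t,y,z,u)$.
The $c_i$ lie in $N$ distinct skies and $G$ does not depend on $N$.
For large $N$ this contradicts Lemma~\ref{lem:critical}.
\end{proof}

\subsection{Complements}
Let $\Cal D_\kk$ be the collection of sets
\[ Y=\{x:\exists y\ f(x,y)=0\},\qquad f\in\Cal C_\kk, \]
where $x,y$ are tuples.
It is closed under positive existential definitions, and contains $<$ and the graphs of members of $\Cal F$.
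Fibers of its members are in $\Cal D_\R$.
For $Y$ presented as above let $Y[R]$ be the set of $x$ which have a witness $y$ with $\|y\|\leq R$.
Then $\{(x,R):x\in Y[R]\}$ is a closed member of $\Cal D_\kk$, and $Y$ is the increasing union of the $Y[R]$.

\begin{lem}
\label{lem:closure}
If $Y\in\Cal D_\kk$ is nonempty then $\operatorname{dist}(\cdot,Y)^2\in\Cal C_\kk$.
So $\Cal D_\kk$ contains the closure of each member, and the complement of each closed member.
\end{lem}

\begin{proof}
Suppose that $g\in\Cal C_\kk$ and that $\inf_yg(x,y)$ is finite and continuous in $x$.
The minimum of $g(x,ty)$ over $y$ in the unit cube $[-1,1]^l$ decreases to this infimum as $t\to+\infty$.
By Dini's theorem the infimum is in $\Cal C_\kk$.
The same holds for suprema.
For example $1/(1+R^2)=\sup_w(2w-(1+R^2)w^2)$ is in $\Cal C_\kk$.
With $Y$ and $f$ as above, put
\begin{align*}
\rho_1(x,R,t)&:=\inf_{x',y}\Big(\|x-x'\|^2+\frac{\|y\|^2}{1+R^2}+t^2f(x',y)^2\Big),\\
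\rho_2(x,R)&:=\inf_{f(x',y)=0}\Big(\|x-x'\|^2+\frac{\|y\|^2}{1+R^2}\Big).
\end{align*}
The expressions being minimized tend to infinity with $(x',y)$, locally uniformly in $(x,R)$.
It follows that $\rho_1,\rho_2$ are continuous and that $\rho_2=\sup_t\rho_1$.
Also $\operatorname{dist}(x,Y)^2=\inf_R\rho_2(x,R)$.
So these three functions are in $\Cal C_\kk$.
For the last assertion note that $g\neq0$ is equivalent to $\exists w\,(wg=1)$.
\end{proof}

\begin{lem}
\label{lem:finite}
If $Y\subseteq\R$ is in $\Cal D_\R$ and has empty interior then $Y$ is finite.
\end{lem}

\begin{proof}
First suppose that $Y$ is closed.
The sets $\pm Y$ and $\{x\geq1:c\pm1/x\in Y\}$, for $c\in\R$, have empty interior and are zero sets of members of $\Cal C_\R$ by Lemma~\ref{lem:closure}.
By Lemma~\ref{lem:unary} they are bounded above.
So $Y$ is bounded and has no accumulation point.
\medskip

\noindent
In general each $Y[R]$ is finite by the closed case.
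For $x\in Y$ let $R(x)$ be the least $R$ with $x\in Y[R]$.
Let $X:=\{(x,R):x\in Y[R]\}$ and $X':=\{(x,R)\notin X:(x,R+1)\in X\}$.
Then $X'$ is the locally finite union of the segments $\{x\}\times[R(x)-1,R(x))$, so $X\cap\cl(X')=\{(x,R(x)):x\in Y\}$.
Thus $\{R(x):x\in Y\}$ is in $\Cal D_\R$.
It is closed and discrete, hence finite.
So $Y=Y[R]$ for some $R$.
\end{proof}

\begin{lem}
\label{lem:baire}
The following hold for every $n$.
\begin{enumerate}
\item If $Y\subseteq\R^n\times\R$ is in $\Cal D_\R$ and has empty interior then $Y_x$ is finite for comeager many $x$.
\item If $Y\subseteq\R^n$ is in $\Cal D_\R$ then the boundary of $Y$ is nowhere dense.
\item If $Y\subseteq\R^n\times\R^l$ is in $\Cal D_\R$ then $\cl(Y)_x=\cl(Y_x)$ for comeager many $x$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the set $Y$ is $F_\sigma$, hence meager.
Apply the Kuratowski-Ulam theorem and Lemma~\ref{lem:finite}.
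\medskip

\noindent
We show that (2) implies (3) for the same $n$.
For a rational open box $U\subseteq\R^l$ let $X_U:=\{x:Y_x\cap U\neq\emptyset\}$.
If $\cl(Y)_x\neq\cl(Y_x)$ then $x\in\cl(X_U)\setminus X_U$ for some $U$.
By (2) this happens only on a meager set.
\medskip

\noindent
We prove (2) by induction, the case $n=0$ being trivial.
Suppose that $Y\subseteq\R^{n+1}$ is in $\Cal D_\R$ and has empty interior.
By (1) and (3), $\cl(Y)_x$ is finite for comeager many $x\in\R^n$, so $Y$ is nowhere dense.
Now let $Y$ be arbitrary and apply this to its intersections with open boxes.
We see that $Y$ has an interior point in every open box in which it is dense.
So its boundary contains no open box.
\end{proof}

\begin{lem}
\label{lem:complement}
$\Cal D_\kk$ is closed under complements.
\end{lem}

\begin{proof}
The dimension of $Y\subseteq\R^n$ is the largest $e$ such that some coordinate projection of $Y$ to $\R^e$ has interior, and is $-1$ if $Y$ is empty.
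We use induction on the dimension $e$ of $Y\in\Cal D_\kk$, and may assume $e\geq0$.
Put
\[ N[R]:=\cl(Y)\setminus Y[R],\qquad Z:=\bigcap_{R\in\N}\cl(N[R]). \]
Then $Z\times\{0\}$ is the intersection of $\R^n\times\{0\}$ with the closure of $\{(x,1/R):R>0,\ x\in N[R]\}$.
So $Z\in\Cal D_\kk$.
As $\cl(Y)\setminus Y\subseteq Z$, the complement of $Y$ is the union of $\R^n\setminus\cl(Y)$ and $Z\setminus(Y\cap Z)$.
It therefore suffices to show that $Z$ has dimension less than $e$.
\medskip

\noindent
Fix a coordinate projection to $\R^e$ and take fibers with respect to it.
Every coordinate projection of $Y$ to $\R^{e+1}$ has empty interior.
So by Lemma~\ref{lem:baire} the following hold for comeager many $x\in\R^e$: the fiber $Y_x$ is finite, $\cl(Y)_x=Y_x$, and $\cl(N[R])_x=\cl(N[R]_x)$ for all $R\in\N$.
For such $x$ the set $N[R]_x$ is empty when $R$ is large, so $Z_x$ is empty.
Hence the projection of $Z$ has no interior.
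\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemma~\ref{lem:complement} every set definable over $\kk$ in $(\R,+,\times,<,\Cal F)$ is in $\Cal D_\kk$.
By Lemmas~\ref{lem:baire} and~\ref{lem:finite} a definable subset of $\R$ has finite boundary.
So the structure is o-minimal.
If $c\in\R$ is definable over $K$ then $f(x):=(x-c)^2$ is in $\Cal C_K$ by Lemma~\ref{lem:closure}.
So $c=(f(0)-f(1)+1)/2$ is in $K$ by Lemma~\ref{lem:unary}.
It follows that every nonempty $K$-definable subset of $\R$ meets $K$, and the Tarski-Vaught test applies.
\end{proof}

\section{A superexponential without unlikely intersections}
\label{section:construction}
\noindent
For a function $f$ and a finite set $S$ put $J^k_f(S):=\{f^{(j)}(s):s\in S,\ 0\leq j\leq k\}$.
For an $n$-tuple $s$ we let $J^k_f(s)$ be the corresponding tuple of length $n(k+1)$.
A \textbf{pair} $(E,F)$ consists of a superexponential $E$ and a set $F$ with $1\in F\subseteq A\cap[1,2)$ such that
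\begin{enumerate}
\item[(P1)] for each finite $Z\subseteq F$, $\rk J^k_E(Z)-(k+1)|Z|$ is bounded below as $k$ varies.
\end{enumerate}
Let $K(E,F):=\dcl\{E^{(j)}(a):a\in F,\ j\geq0\}$.
This field is countable.
The pair is \textbf{admissible} if
\begin{enumerate}
\item[(P2)] for each finite $S\subseteq(1,2)\setminus F$ and each $k$,
\[ \rk\big(J^k_E(S)/K(E,F)\big)+\ld(S)\geq(k+1)|S|. \]
\end{enumerate}
It is \textbf{strict} if this inequality is strict whenever $S$ is nonempty.
Strictness is our substitute for the Mordell-Lang property.

\begin{prop}
\label{prop:strict}
For each $c_0\in\R$ there is a strict pair $(E,F)$ with $c_0\in K(E,F)$.
\end{prop}

\subsection{Bounded points}
We first extend (P2) to nonstandard points.
Lemma~\ref{lem:bounded} is used both in the construction and in Section~\ref{section:skies}.

\begin{lem}
\label{lem:bounded}
Let $(E,F)$ be admissible and $K:=K(E,F)$.
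Let $f$ be an internal smooth function on $\R^*_{>0}$ such that, for all $j\in\N$, $f^{(j)}$ agrees with $E^{(j)}$ on $F$ and $\st f^{(j)}(s)=E^{(j)}(\st s)$ whenever $\st s\in[1,2)$.
Let $S\subseteq\Fin\setminus F$ be finite with $\st S\subseteq[1,2)$, let $k\in\N$, and let $K_1\subseteq K$ be finite.

Then there is a finite $K_0$ with $K_1\subseteq K_0\subseteq K$ and the following property.
If a subfield $M$ of $\R^*$ contains $K_0$, $J^k_f(S)$, and $(A+\spn S)\cap\Inf$, then
\[ \rk(\st M/K_0)+\ld(\st S)\geq(k+1)|S|. \]
The inequality is strict if $(E,F)$ is strict and $\st M\not\subseteq K$.
\end{lem}

\begin{proof}
Let $Z:=F\cap\st S$ and $Z':=(\st S)\setminus F$.
The integer $\rk(K_1\cup J^l_E(Z))-(l+1)|Z|$ is nonincreasing in $l$ and is bounded below by (P1).
Fix $l$ from which it is constant and let $K_0:=K_1\cup J^l_E(Z)$.
Then the $E^{(j)}(c)$ with $c\in Z$ and $j>l$ are independent over $K_0$.
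\medskip

\noindent
For $c\in\st S$ let $S_c:=\{s\in S:\st s=c\}$ and $n_c:=(k+1)|S_c|$.
If $c\in Z'$ we apply Fact~\ref{fact:dd} to $S_c$, with all multiplicities $k+1$, and obtain $E^{(j)}(c)\in\st M$ for $j<n_c$.
If $c\in Z$ then $c\notin S_c$ and $s-c\in M$ for all $s\in S_c$.
So we may add $c$ with multiplicity $l+1$, and obtain $E^{(j)}(c)\in K\cap\st M$ for $j\leq l+n_c$.
Hence
\[ \rk(\st M/K_0)\geq\sum_{c\in Z}n_c+\rk(\st M/K). \]
Apply (P2) to $Z'$ and a large order, and discard the derivatives at $c$ of order at least $n_c$.
Each discarded derivative lowers the rank by at most one, so
\[ \rk(\st M/K)+\ld(\st S)\geq\sum_{c\in Z'}n_c. \]
The two displays give the inequality.
Suppose that $(E,F)$ is strict and $\st M\not\subseteq K$.
Then the second display is strict, by strictness of the pair if $Z'\neq\emptyset$, and because $\rk(\st M/K)\geq1$ if $Z'=\emptyset$.
\end{proof}

\subsection{Tests}
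Let $(E,F)$ be a pair with $F$ finite.
Let $\Cal E(E,F)$ be the set of superexponentials with the same Taylor series as $E$ at each point of $F$.
Restriction to $[1,2]$ identifies $\Cal E(E,F)$ with the set of smooth functions which have positive derivative and the same Taylor series as $E$ at each point of $F\cup\{2\}$.
This is an open subset of a closed affine subspace of the Fr\'echet space $C^\infty[1,2]$, and we give it the induced topology.
By the functional equation, convergence in $\Cal E(E,F)$ implies convergence of all derivatives on compact subsets of $\R_{>0}$.
For each $\tilde E\in\Cal E(E,F)$, $(\tilde E,F)$ is a pair and $K(\tilde E,F)=K(E,F)$.
\medskip

\noindent
A \textbf{test} over a subfield $K$ of $\R$ is a tuple $\tau=(n,k,P,Y)$ such that:
\begin{enumerate}
\item $n\geq1$ and $P\subseteq\R^n$ is a nonempty affine subspace given by equations $\sum_iq_is_i=a$ with $q_i\in\Q$ and $a\in A$,
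\item $Y\subseteq\R^{n(k+1)}$ is a $C^1$-cell definable over $K$ in $\Sa R_0$,
\item $\dim P+\dim Y\leq n(k+1)$.
\end{enumerate}
There are countably many tests over a countable field.
For any pair $(E,F)$, a \textbf{solution} of $\tau$ for $(E,F)$ is an $s\in P$ whose coordinates are distinct elements of $(1,2)\setminus F$ and which satisfies $J^k_E(s)\in Y$.
It is \textbf{nondegenerate} if equality holds in (3) and the derivative of $J^k_E$ at $s$ takes no nonzero vector tangent to $P$ to a vector tangent to $Y$.
\medskip

\noindent
A real tuple $s$ lies in a subspace as in (1) of dimension $\ld(s)$.
By $C^1$-cell decomposition~\cite[Chapter 7]{D98}, a real tuple of rank $e$ over $K$ lies in a $C^1$-cell over $K$ of dimension $e$.
So $(E,F)$ is admissible if all solutions of all tests over $K(E,F)$ are nondegenerate, and is strict if these tests have no solutions.

\begin{lem}
\label{lem:generic}
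Let $(E,F)$ be a pair with $F$ finite and let $\tau$ be a test.
For comeager many $\tilde E\in\Cal E(E,F)$ all solutions of $\tau$ for $(\tilde E,F)$ are nondegenerate.
\end{lem}

\begin{proof}
This is the usual proof of Thom's transversality theorem.
Fix disjoint compact intervals $I_1,\dots,I_n\subseteq(1,2)\setminus F$ and a compact $Q\subseteq Y$.
Consider the set of $\tilde E$ for which all solutions $s\in\prod_iI_i$ with $J^k_{\tilde E}(s)\in Q$ are nondegenerate.
It is open by compactness.
Countably many choices of $I_i$ and $Q$ cover all solutions, so it suffices to show that it is dense.
\medskip

\noindent
Take smooth functions $\beta_i$ with disjoint compact supports in $(1,2)\setminus F$ such that $\beta_i=1$ on an open interval $U_i\supseteq I_i$.
Given $\tilde E$ and an $n$-tuple $w$ of polynomials of degree at most $k$, let $E_w:=\tilde E+\sum_i\beta_iw_i$ on $[1,2]$.
For each $(s,y)\in(P\cap\prod_iU_i)\times Y$ there is a unique $w=\Psi(s,y)$ with $J^k_{E_w}(s)=y$.
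The map $\Psi$ is $C^1$, and the dimension of its domain is at most that of its target.
By Sard's theorem it has arbitrarily small regular values $w$.
At a preimage $(s,y)$ of such a $w$ the derivative of $\Psi$ is bijective.
Its kernel consists of the pairs of tangent vectors $(\sigma,\sigma')$ with $DJ^k_{E_w}(s)\sigma=\sigma'$.
So $s$ is nondegenerate.
\end{proof}

\noindent
Lemma~\ref{lem:compact} shows that solutions cannot degenerate under small perturbations.
Their coordinates do not collide with each other or with $F$, and their derivatives do not approach the frontier of $Y$.

\begin{lem}
\label{lem:compact}
Let $(E,F)$ be admissible with $F$ finite and let $\tau$ be a test over $K(E,F)$.
Suppose that $E_\nu\to E$ in $\Cal E(E,F)$ and that $s^\nu$ is a solution of $\tau$ for $(E_\nu,F)$.
Then a subsequence of $(s^\nu)$ converges to a solution of $\tau$ for $(E,F)$.
\end{lem}

\begin{proof}
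Fix an infinite index $\nu$ and put $f:=E_\nu$ and $s:=s^\nu$.
It suffices to show that $\st s$ is a solution.
Let $S$ be the set of coordinates of $s$, with each $s_i$ of standard part $2$ replaced by $s_i-1$.
Then $|S|=n$ and $S\cap F=\emptyset$.
We have $J^k_f(S)\subseteq\dcl J^k_f(s)$, as $f(t-1)=\log f(t)$ and $f(t)$ is infinitely close to $1$ when $\st t=2$.
Let $K_0$ be given by Lemma~\ref{lem:bounded}, where $K_1$ contains parameters for $Y$.
Put
\[ V_0:=(A+\spn S)\cap\Inf,\qquad M:=\dcl\big(K_0\cup J^k_f(s)\cup V_0\big). \]
We have $\dim V_0=\ld(S)-\ld(\st S)$ and $\ld(S)\leq\dim P$.
So
\[ \rk(M/K_0)\leq\dim Y+\dim P-\ld(\st S)\leq n(k+1)-\ld(\st S)\leq\rk(\st M/K_0). \]
By Fact~\ref{fact:wilkie}, $M$ has no nonzero infinitesimals.
In particular $V_0=0$, so the coordinates of $\st s$ are distinct and lie outside $F\cup\{2\}$.
Clearly $\st s\in P$ and $J^k_E(\st s)\in\cl(Y)$.
The set $\cl(Y)\setminus Y$ is closed.
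If it is nonempty then its distance from $J^k_f(s)$ is a positive element of $M$, hence is not infinitesimal.
So $J^k_E(\st s)\in Y$.
\end{proof}

\noindent
We dispose of a test by moving the coordinates of its solutions into $A$ and adding them to $F$.

\begin{lem}
\label{lem:step}
Let $(E,F)$ be a pair with $F$ finite, $\Cal U$ a nonempty open subset of $\Cal E(E,F)$, and $\tau$ a test over $K(E,F)$.
There are a pair $(E^+,F^+)$, with $F^+\supseteq F$ finite, and an open neighbourhood $\Cal U^+\subseteq\Cal U$ of $E^+$ in $\Cal E(E^+,F^+)$, such that $\tau$ has no solution for $(\tilde E,F^+)$ when $\tilde E\in\Cal U^+$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:generic} and the Baire category theorem we may assume that $E\in\Cal U$ and that all solutions for $(E,F)$ of all tests over $K(E,F)$ are nondegenerate.
So $(E,F)$ is admissible.
\medskip

\noindent
Suppose that $E_\nu\to E$ and that $s^\nu\neq t^\nu$ are solutions of $\tau$ for $(E_\nu,F)$.
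These two sequences cannot converge to the same solution $s$ for $(E,F)$.
Otherwise let $\sigma$ be a limit point of $(s^\nu-t^\nu)/\|s^\nu-t^\nu\|$.
Then $\sigma$ is a unit vector tangent to $P$.
The vector $DJ^k_E(s)\sigma$ is a limit of rescaled secants of the $C^1$-submanifold $Y$, so it is tangent to $Y$.
This contradicts nondegeneracy.
Combining this with Lemma~\ref{lem:compact} we see that the set $\Sigma$ of solutions for $(E,F)$ is finite.
We also see that, after shrinking $\Cal U$ around $E$, there are at most $|\Sigma|$ solutions for $(\tilde E,F)$ for every $\tilde E\in\Cal U$.
\medskip

\noindent
Let $Z$ be the set of coordinates of members of $\Sigma$.
Choose a basis of $A+\spn Z$ modulo $A$ and send its members to nearby rationals.
This gives a $\Q$-linear retraction $\rho:A+\spn Z\to A$ which moves the points of $Z$ as little as we like.
Fix smooth functions $\beta_z$, for $z\in Z$, with disjoint compact supports in $(1,2)\setminus F$ and with $\beta_z=1$ near $z$.
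Define $E^+$ on $[1,2]$ by
\[ E^+(t):=E\Big(t+\sum_{z\in Z}(z-\rho(z))\beta_z(t)\Big). \]
When $\rho$ is close enough to the identity on $Z$, we have $E^+\in\Cal U$, the $\rho(z)$ are distinct points of $(1,2)\setminus F$, and the derivatives of $E^+$ at $\rho(z)$ are those of $E$ at $z$.
Let $F^+:=F\cup\rho(Z)$.
By (P2) for $(E,F)$,
\[ \rk J^j_{E^+}(F^+)\geq\rk J^j_E(F)+(j+1)|Z|-|Z|\quad\text{for all }j. \]
So (P1) holds for $F^+$, and hence for its subsets.
\medskip

\noindent
Let $\Cal U^+:=\Cal U\cap\Cal E(E^+,F^+)$ and $\tilde E\in\Cal U^+$.
The map $\rho$ preserves the equations of $P$.
So the tuples $\rho(s)$ with $s\in\Sigma$ are $|\Sigma|$ distinct solutions for $(\tilde E,F)$, and there are no others.
Their coordinates lie in $F^+$, so there is no solution for $(\tilde E,F^+)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strict}]
By Borel's theorem there is a smooth germ $\phi$ at $1$ such that $\phi(1)=0$, $\phi'(1)=1$, $\phi''(1)=c_0$, and the higher derivatives at $1$ are independent.
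Choose a smooth function on $[1,2]$ with positive derivative which is $\phi(t)$ near $1$ and $e^{\phi(t-1)}$ near $2$.
It extends to a superexponential $E_0$, and $(E_0,F_0)$ is a pair for $F_0:=\{1\}$.
\medskip

\noindent
Fix a complete metric on $C^\infty[1,2]$.
Repeated application of Lemma~\ref{lem:step} gives pairs $(E_i,F_i)$, with the $F_i$ finite and increasing, and decreasing sets $\Cal U_i$.
We arrange that $\Cal U_i$ is a neighbourhood of $E_i$ in $\Cal E(E_i,F_i)$, is closed in $C^\infty[1,2]$, and has diameter at most $2^{-i}$.
The fields $K(E_i,F_i)$ are countable and increasing.
So we can also arrange that every test over any of them is treated at some stage.
Let $E$ be the unique point of $\bigcap_i\Cal U_i$ and $F:=\bigcup_iF_i$.
Then $(E,F)$ is a pair and $K(E,F)=\bigcup_iK(E_i,F_i)$.
A test over this field has no solution for $(E,F_i)$ for some $i$, hence none for $(E,F)$.
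\end{proof}

\begin{lem}
\label{lem:K}
Let $(E,F)$ be strict and $K:=K(E,F)$.
Then $F=A\cap[1,2)$, $K=E(A_{>0})$, and $E^{(j)}(A_{>0})\subseteq K$ for all $j$.
\end{lem}

\begin{proof}
For $s\in(1,2)\setminus F$, strictness with $k=0$ gives $\rk(E(s)/K)+\ld(\{s\})=2$.
So $s\notin A$ and $E(s)\notin K$.
This proves that $F=A\cap[1,2)$ and $K\cap[0,1)=E(F)$.
The rest follows from the functional equation, as $K$ is closed under $\exp$ and $\log$.
\end{proof}

\section{Counting skies}
\label{section:skies}
\noindent
In this section $(E,F)$ is a strict pair and $K:=K(E,F)$.
For $j\geq1$ let $e_j:=E^{(j)}\circ L$.
Let $\Cal F$ be the collection of functions given by terms in $+,\times,\oplus$, the $e_j$, $1/e_1$, and constants from $K$.
It is closed under partial differentiation since
\[ e_j'=\frac{e_{j+1}}{e_1},\qquad\frac{\partial}{\partial x}(x\oplus y)=\frac{e_1(x\oplus y)}{e_1(x)}. \]

\begin{prop}
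\label{prop:skies}
$\Cal F$ and $K$ satisfy \textup{(H1)} and \textup{(H2)}.
\end{prop}

\noindent
Proposition~\ref{prop:skies} needs an analogue of Lemma~\ref{lem:bounded} for infinite points.
There the value group takes the place of the residue field.

\subsection{Infinite points}
This subsection applies to any superexponential.

\begin{lem}
\label{lem:growth}
Eventually $E'\geq E$.
For each $j$ there is $C$ such that eventually $|E^{(j)}|\leq E^C$.
\end{lem}

\begin{proof}
We have $E'(s+1)=E(s+1)E'(s)$, and $E\geq e$ on $[3,\infty)$.
So $E'\to\infty$, and the first claim follows.
Fix $j\geq1$ and let $\mu:=\max(1,|E'|,\dots,|E^{(j)}|)$.
Differentiating the functional equation gives $c\geq1$ such that $\mu(s+1)\leq cE(s+1)\mu(s)^j$ for $s\geq1$.
Take $s_0\geq3$ with $cE(s)^j\leq E(s+1)^{1/2}$ for all $s\geq s_0$.
Take $C\geq2$ with $\mu\leq E^C$ on $[s_0,s_0+1]$.
If $s\geq s_0$ and $\mu(s)\leq E(s)^C$ then
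\[ \mu(s+1)\leq E(s+1)\big(cE(s)^j\big)^C\leq E(s+1)^{1+C/2}\leq E(s+1)^C. \]
So $\mu\leq E^C$ on $[s_0,\infty)$.
\end{proof}

\noindent
We work with germs at $+\infty$.
In this subsection $E_n(s):=E(s-n)$ and $\lambda_n:=\log E_n'$.
Then
\begin{equation}
\label{eq:shift}
E_n'=E_nE_{n+1}',\qquad\lambda_n=E_{n+1}+\lambda_{n+1}.
\end{equation}
Define
\[ w_0:=E',\qquad w_1:=\frac{E'}{E},\qquad w_2:=\frac{E'}{E\lambda_0},\qquad w_{n+1}:=\frac{w_n'}{w_n}\quad(n\geq2). \]

\begin{lem}
\label{lem:w}
We have $w_n/E_n'\to1$ for all $n$.
For $n\geq2$ the germ $w_n$ is in the ring
\[ R_n:=\Z\big[E,\dots,E^{(n-1)},\,1/E,\,1/E',\,1/\lambda_0,\,1/w_2,\dots,1/w_{n-1}\big]. \]
\end{lem}

\begin{proof}
Let $\Cal N$ be the set of smooth germs all of whose derivatives, including the zeroth, tend to $0$.
Then $1+\Cal N$ is a multiplicative group.
Let $\Cal P_n$ be the ring of smooth germs each of whose derivatives is bounded in absolute value by a power of $E_n$.
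It is closed under differentiation and under inverting germs which are at least $1$.
It contains $\Cal N$ and $\Cal P_{n+1}$.
By Lemma~\ref{lem:growth} it contains $E_n$, $1/E_n'$, and $\lambda_n$.
So $\lambda_n\in\Cal P_{n+1}$ by~\eqref{eq:shift}.
\medskip

\noindent
If $g\in\Cal P_{n+1}$ then $g/E_n\to0$ and $(g/E_n)'=(g'-gE_{n+1}')/E_n$.
Hence $g/E_n\in\Cal N$, and also $g/E_n'\in\Cal N$ by~\eqref{eq:shift}.
We show that $w_n\in E_n'(1+\Cal N)$.
We have $w_0=E_0'$, $w_1=E_1'$, and $w_2=E_2'/(1+\lambda_1/E_1)$ with $\lambda_1\in\Cal P_2$.
If $n\geq2$ and $w_n=E_n'(1+g)$ with $g\in\Cal N$ then
\[ w_{n+1}=E_{n+1}'+\lambda_{n+1}'+\frac{g'}{1+g}\in E_{n+1}'+\Cal P_{n+2}\subseteq E_{n+1}'(1+\Cal N). \]

\noindent
For the second claim, $w_2\in R_2$ by definition.
Suppose $w_2,\dots,w_n\in R_n$.
We have $\lambda_0'=E''/E'$ and $(1/w_i)'=-w_{i+1}/w_i$ for $i\geq2$.
So differentiation maps $R_n$ into $R_{n+1}$, and $w_{n+1}=w_n'/w_n\in R_{n+1}$.
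\end{proof}

\begin{lem}
\label{lem:infinite}
Let $k\geq1$, let $T$ be a nonempty finite set of positive infinite elements of $\R^*$, and let $s:=\max T$.
Suppose that $s-t\leq E(s)^{-N}$ for all $t\in T$ and $N\in\N$.
Let $M$ be a subfield of $\R^*$ containing $J^k_E(T)$, $\log E'(s)$, and all differences of elements of $T$.
Then $v(E(s-i))\in v(M^\times)$ for $0\leq i<(k+1)|T|$.
\end{lem}

\begin{proof}
Let $O$ be the valuation ring of elements bounded in absolute value by a power of $E(s)$, and let $\mathfrak m$ be its maximal ideal.
The ring $\tilde M:=(M\cap O)+\mathfrak m$ is the preimage of a subfield of $O/\mathfrak m$.
So it contains the inverse of each of its elements which is at least $1$.
Let $q:=(k+1)|T|-1$, so $q\geq1$.
For $j\leq q$, Fact~\ref{fact:dd} gives $\xi\in[\min T,s]$ with $E^{(j)}(\xi)\in M$.
By Lemma~\ref{lem:growth} and the mean value theorem, $E^{(j)}(\xi)\in O$ and $E^{(j)}(s)-E^{(j)}(\xi)\in\mathfrak m$.
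So $\tilde M$ contains $E(s),\dots,E^{(q)}(s)$, and it also contains $\lambda_0(s)$.
By Lemma~\ref{lem:w} and induction it contains $w_0(s),\dots,w_{q+1}(s)$.
These elements are infinite, so their values lie in $v(M^\times)$.
Finally $v(E(s-i))=v(w_i(s))-v(w_{i+1}(s))$ by Lemma~\ref{lem:w} and~\eqref{eq:shift}.
\end{proof}

\subsection{The count}

\begin{proof}[Proof of Proposition~\ref{prop:skies}]
Let $a\in(\R^*)^m$ and let $x$ be a nonsingular zero of $\Phi(a,\cdot)$, where $\Phi$ is a tuple of terms.
Suppose that the coordinates of $x$ meet $r$ skies.
Let $\epsilon:=1$ if some coordinate of $x$ is in $\Fin$ and has standard part outside $K$, and $\epsilon:=0$ otherwise.
It suffices to show that $r+\epsilon\leq m$.
We construct a $\dcl$-closed field $M$ and estimate its rank from both sides.
\medskip

\noindent
Let $B$ be the finite set consisting of the coordinates of $x$ and the values at $(a,x)$ of all subterms of $\Phi$.
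Let $S_0:=L(B)$.
Fix $k\geq1$ such that $j\leq k$ whenever $e_j$ occurs in $\Phi$.
Let $K_1$ consist of $J^k_E(S_0\cap A)$ and the constants in $\Phi$.
By Lemma~\ref{lem:K}, $K_1\subseteq K$.
Let $V:=A+\spn S_0$, let $V_0:=V\cap\Inf$, and let $V_\infty$ be a $\Q$-linear complement of $V\cap\Fin$ in $V$.
\medskip

\noindent
\emph{Step 1: representatives.}
We choose one representative of each coset of $\Z$ which meets $S_0\setminus A$.
For a coset in $\Fin$ take the representative with standard part in $[1,2)$, and let $S_{\mathrm b}$ be the set of these.
Let $K_0$ be given by Lemma~\ref{lem:bounded} for $f=E$, $S_{\mathrm b}$, $k$, and $K_1$.
\medskip

\noindent
Call positive infinite $s,t$ equivalent if $v(E(s-i))=v(E(t-j))$ for some $i,j\in\N$.
If $v(E(s))=v(E(t))$ then $E(s-1)-E(t-1)\in\Fin$, so $v(E(s-i))=v(E(t-i))$ for all $i\in\N$.
So this is an equivalence relation.
Moreover we can choose the remaining representatives to form sets $T_1,\dots,T_p$ such that $v\circ E$ is constant on each $T_\alpha$ and members of different $T_\alpha$ are inequivalent.
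Put $s_\alpha:=\max T_\alpha$ and $z_\alpha:=E(s_\alpha)$.
For $t\in T_\alpha$, Lemma~\ref{lem:growth} gives
\[ 0\leq(s_\alpha-t)E(t-1)\leq E(s_\alpha-1)-E(t-1)\in\Fin. \]
So $(s_\alpha-t)E(s_\alpha-1)\in\Fin$, and
\begin{equation}
\label{eq:close}
s_\alpha-t\leq E(s_\alpha-h)^{-N}\quad\text{for all }t\in T_\alpha\text{ and all }h,N\in\N\text{ with }h\geq2.
\end{equation}

\noindent
\emph{Step 2: independent values.}
Let $y_{p+1},\dots,y_{p+r}$ be the least elements of $B$ in the $r$ given skies.
For $p<\beta\leq p+r$ let $z_\beta$ be the element of $V_\infty$ with $z_\beta-L(y_\beta)\in\Fin$.
It lies in the sky of $y_\beta$.
Put
\[ \gamma_{\alpha,i}:=v(\log_iz_\alpha)\qquad(1\leq\alpha\leq p+r,\ i\in\N). \]
We claim that these values are pairwise distinct.
Suppose $\gamma_{\alpha,i}=\gamma_{\beta,j}$.
If $\alpha=\beta$ then $i=j$, so assume $\alpha<\beta$.
By the choice of the $T_\alpha$ we have $\beta>p$.
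As $z_\alpha$ and $z_\beta$ lie in the same sky we have $\alpha\leq p$.
Now $s_\alpha\in L(y)+\Z$ for some $y\in B$, and $y$ lies in the sky of $z_\alpha$.
So $y\geq y_\beta$.
Therefore $\log_iz_\alpha=E(s_\alpha-i)\geq E(z_\beta-N)$ for some $N\in\N$.
This exceeds $z_\beta^2$, a contradiction.
\medskip

\noindent
It follows that the $\gamma_{\alpha,i}$ are $\Q$-linearly independent.
Indeed, a relation $\sum q_{\alpha,i}\gamma_{\alpha,i}=0$ says that $\sum q_{\alpha,i}\log_{i+1}z_\alpha\in\Fin$, and the $\log_{i+1}z_\alpha$ are infinite elements with distinct values.
\medskip

\noindent
\emph{Step 3: shifting down.}
A \textbf{link} is a pair $(t,t+1)$ with $t>0$, and its value is $v(E(t+1))$.
Join each element of $S_0\setminus A$ to its representative by a finite chain of links.
Let $\Delta_1$ be the $\Q$-span of the values of these links and of $v(E'(s_1)),\dots,v(E'(s_p))$.
As $\Delta_1$ is finite-dimensional, there is $h\geq2$ such that its intersection with the span of all the $\gamma_{\alpha,i}$ lies in the span of those with $i<h$.
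Put
\[ \Delta:=\Delta_1+\spn\{\gamma_{\alpha,i}:\alpha\leq p+r,\ i<h\},\qquad S:=S_{\mathrm b}\cup\bigcup_{\alpha\leq p}(T_\alpha-h). \]
We have the following.
\begin{enumerate}
\item[(a)] The $\gamma_{\alpha,i}$ with $i\geq h$ are linearly independent modulo $\Delta$.
\item[(b)] Each element of $S_0\setminus A$ is joined to an element of $S$ by a chain of links with values in $\Delta$. For infinite elements we continue the earlier chain from $t\in T_\alpha$ down to $t-h$.
\item[(c)] For $\alpha\leq p$ the value $v(E'(s_\alpha-h))=v(E'(s_\alpha))-\sum_{i<h}\gamma_{\alpha,i}$ is in $\Delta$.
\end{enumerate}
Let $S_1$ consist of $S_0$ and all points on the chains in (b).
\medskip

\noindent
\emph{Step 4: the upper bound.}
Let $d$ be as in Fact~\ref{fact:d}.
For positive $s,y\in\R^*$ put
\[ \theta(s):=\frac{d(E(s))}{E'(s)},\quad\omega_j(s):=d(E^{(j)}(s))-E^{(j+1)}(s)\theta(s),\quad\kappa(y):=\frac{dy}{y}-d(\log y). \]
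We have $\kappa(yy')=\kappa(y)+\kappa(y')$, and $\kappa(y)=0$ when $v(y)=0$.
So $\kappa(y)$ is a $\Q$-linear function of $v(y)$.
Let $W$ be the subspace of $\Omega$ spanned by:
\begin{enumerate}
\item $da_1,\dots,da_m$, $dK_0$, $dV_0$, and $dV_\infty$,
\item all $\kappa(y)$ with $v(y)\in\Delta$,
\item all $\omega_j(s)$ with $s\in S$ and $1\leq j\leq k$,
\item all $\sum_{s\in S}q_s\theta(s)$ with $q_s\in\Q$ and $\sum_{s\in S}q_ss\in A$.
\end{enumerate}
The vectors in (4) span a space of dimension at most $|S|-\ld(S)$.
Also
\[ \ld(S)=\dim V/A\geq\dim V_0+\dim V_\infty+\ld(\st S_{\mathrm b}). \]
Let $M:=\{y\in\R^*:dy\in W\}$.
By Fact~\ref{fact:d}, $M$ is $\dcl$-closed and
\begin{equation}
\label{eq:upper}
\rk M\leq m+\rk K_0+\dim\Delta+(k+1)|S|-\ld(\st S_{\mathrm b}).
\end{equation}

\noindent
\emph{Step 5: $M$ contains $B$ and $J^k_E(S_1)$.}
Write $\equiv$ for congruence modulo $W$.
Call $s$ good if $\omega_j(s)\equiv0$ for $1\leq j\leq k$.
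Let $(t,t+1)$ be a link with value in $\Delta$, and put $\hat E(s):=E(s+1)$.
By (2), $d(\hat E(t))\equiv\hat E(t)\,d(E(t))$, so $\theta(t+1)\equiv\theta(t)$.
The smooth real functions $g$ with $d(g(t))\equiv g'(t)\theta(t)$ form a ring, which contains $\hat E$ and $1/\hat E$.
For $j\geq1$, $\hat E^{(j)}$ is a polynomial over $\Z$ in $\hat E,E',\dots,E^{(j)}$, and $E^{(j)}$ is a polynomial over $\Z$ in $1/\hat E,\hat E',\dots,\hat E^{(j)}$.
So $t$ is good if and only if $t+1$ is good.
\medskip

\noindent
By (3) and (b), every point on the chains is good.
If $s\in S_0\cap A$ then $J^k_E(s)\subseteq K_0$, so $s$ is good and $\theta(s)\equiv0$.
Suppose that $s,t,s+t\in S_0$.
Each of these either lies in $A$, or differs by an integer from a member of $S$ with congruent $\theta$.
So (4) gives $\theta(s+t)\equiv\theta(s)+\theta(t)$.
Hence for $y\in B$ and $1\leq j\leq k$ we have $d(e_j(y))\equiv e_j'(y)\,dy$, and for $y,z,y\oplus z\in B$ we have
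\[ d(y\oplus z)\equiv\frac{e_1(y\oplus z)}{e_1(y)}\,dy+\frac{e_1(y\oplus z)}{e_1(z)}\,dz. \]
Induction on subterms $\varphi$ of $\Phi$ now gives
\[ d(\varphi(a,x))\equiv\sum_i\frac{\partial\varphi}{\partial x_i}(a,x)\,dx_i. \]
As $x$ is a nonsingular zero, all $dx_i$ are in $W$.
So $B\subseteq M$.
Then $\theta\equiv0$ on $S_0$, hence on $S_1$.
All points of $S_1$ are good, so $J^k_E(S_1)\subseteq M$.
\medskip

\noindent
\emph{Step 6: the lower bound.}
By (2), if $y\in M$ is positive and $v(y)\in\Delta$ then $\log y\in M$.
Each $z_\alpha$ is in $M$, so $\log_iz_\alpha\in M$ for all $i\leq h$.
With Step 5 this shows that the $\Q$-vector space $v(M^\times)$ contains $\Delta$ and each $\gamma_{\beta,h}$ with $\beta>p$.
For $\alpha\leq p$ we have $\log E'(s_\alpha-h)\in M$ by (c), and differences of elements of $T_\alpha$ lie in $V_0\subseteq M$.
So by~\eqref{eq:close} we may apply Lemma~\ref{lem:infinite} to $T_\alpha-h$.
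It gives $\gamma_{\alpha,h+i}\in v(M^\times)$ for $0\leq i<(k+1)|T_\alpha|$.
By (a),
\[ \dim v(M^\times)\geq\dim\Delta+(k+1)|S\setminus S_{\mathrm b}|+r. \]
By Lemma~\ref{lem:bounded},
\[ \rk(\st M)\geq\rk K_0+(k+1)|S_{\mathrm b}|-\ld(\st S_{\mathrm b})+\epsilon. \]
Adding these and applying Fact~\ref{fact:wilkie}, we obtain
\[ \rk M\geq r+\epsilon+\rk K_0+\dim\Delta+(k+1)|S|-\ld(\st S_{\mathrm b}). \]
Comparison with~\eqref{eq:upper} gives $r+\epsilon\leq m$.
\end{proof}

\section{New o-minimal expansions of $(\Q,+,<)$}
\label{section:examples}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Take a strict pair $(E,F)$ with $c_0\in K:=K(E,F)$, as in Proposition~\ref{prop:strict}.
By Lemma~\ref{lem:K}, $K=E(A_{>0})$.
By Proposition~\ref{prop:skies} and Theorem~\ref{thm:criterion}, $(\R,+,\times,<,\Cal F)$ is o-minimal and $K$ is an elementary substructure.
Both properties pass to the reduct $(\R,+,\times,<,\oplus)$.
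\end{proof}

\noindent
It remains to pull back the field along a character.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By H\"older's theorem we may assume that $A$ is a $\Q$-subspace of $\R$ containing $1$.
Take $E$ as in Theorem~\ref{thm:real}.
Let $\Sa R:=(\R,+,\times,<,\oplus)$ and $K:=E(A_{>0})$.
Note that $\Sa R$ defines $e^x=x\oplus0$.
Let $\chi:\R\to\R$ be the odd function with $\chi(s)=E(s+1)$ for $s\geq0$.
It is an increasing bijection, and $\chi(A)=K$.
Let $\star$ be the pushforward of $+$ by $\chi$.
For $x,y>0$ we have
\[ x\star y=\exp(\log x\oplus\log y). \]
The identity of $\star$ is $0$ and the $\star$-inverse of $x$ is $-x$.
Any equation $x\star y=z$ between nonzero elements can be rearranged into one between their absolute values.
So the group $(\R,\star)$ is $\Sa R$-definable without parameters, and $\chi$ maps $A$ isomorphically onto its group of $K$-points.
\medskip

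\noindent
As $K$ is an elementary substructure of $\Sa R$, it is a real closed field and $(K,\star,<,+,\times)$ is o-minimal.
Let $\boxplus,\boxtimes$ be the pullbacks by $\chi$ of the field operations of $K$.
Then $\chi$ is an isomorphism
\[ (A,+,<,\boxplus,\boxtimes)\to(K,\star,<,+,\times). \]
This gives (1) and o-minimality.
As $\chi(0)=0$ and $\chi(1)=1$, inversion for $\boxtimes$ maps the interval $(0,1)$ of $A$ onto $(1,\infty)$, and so is a pole.
Let $f(a):=a\boxplus a$.
For $a>0$ we have $E(f(a))-E(a)=\log2$.
Since $E'\to\infty$, the difference $f(a)-a$ is positive and tends to $0$.
So $f$ is not eventually affine.
\medskip

\noindent
As $c_0$ varies, the countable fields $K$ cover $\R$, so there are continuum many of them.
Distinct subfields of $\R$ are not isomorphic as ordered fields, so we obtain continuum many pairs $(\boxplus,\boxtimes)$.
Each of the resulting structures has only countably many definable operations.
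Hence they fall into continuum many classes under interdefinability.
\end{proof}

\section{A question on uncountable groups}
\label{section:question}
\noindent
The real field shows that some uncountable archimedean groups have o-minimal expansions with poles.
Not all divisible ones do.

\begin{prop}
\label{prop:codim}
Let $H$ be a $\Q$-subspace of $\R$ of codimension one.
Then no o-minimal expansion of $(H,+,<)$ has a pole.
\end{prop}

\begin{proof}
After rescaling, $1\in H$.
Let $f:H\to H$ be definable in an o-minimal expansion, and extend it to $\R$ by Fact~\ref{fact:ls}.
For $x\in\R\setminus H$ we have $f(x)=qx+a$ for some $q\in\Q$ and $a\in H$.
The solution set of this equation is definable over $H$, so its boundary lies in $H$.
Hence $f$ is affine near $x$.
The set of points near which $f$ is continuous and preserves midpoints is definable and dense, hence cofinite.
So $f$ is affine on each of finitely many intervals which cover all but finitely many points.
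It therefore maps bounded sets to bounded sets.
\end{proof}

\noindent
Which $\Q$-subspaces of $\R$ have an o-minimal expansion with a pole?
Our construction treats countably many tests, one at a time.
We do not know whether Theorem~\ref{thm:main} extends, in ZFC, to all nonzero subspaces of cardinality less than the continuum.

\begin{thebibliography}{99}

\bibitem{dB} C. de Boor, Divided differences, \emph{Surv. Approx. Theory} 1 (2005), 46--69.

\bibitem{Bo} M. Boshernitzan, Hardy fields and existence of transexponential functions, \emph{Aequationes Math.} 30 (1986), 258--280.

\bibitem{Cl} F. H. Clarke, \emph{Optimization and nonsmooth analysis}, Wiley, 1983.

\bibitem{CD} P. Cubides Kovacsics and F. Delon, On o-minimal expansions of $(\Q,<,+,0)$, arXiv:1704.03050.

\bibitem{D86} L. van den Dries, A generalization of the Tarski-Seidenberg theorem, and some nondefinability results, \emph{Bull. Amer. Math. Soc.} 15 (1986), 189--193.

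\bibitem{D97} L. van den Dries, $T$-convexity and tame extensions II, \emph{J. Symbolic Logic} 62 (1997), 14--34.

\bibitem{D98} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{Ed} M. J. Edmundo, Structure theorems for o-minimal expansions of groups, \emph{Ann. Pure Appl. Logic} 102 (2000), 159--181.

\bibitem{FK} A. Fornasiero and E. Kaplan, Generic derivations on o-minimal structures, \emph{J. Math. Log.} 21 (2021), 2150007.

\bibitem{Fu} Y. Fu, Towards trans-exponential o-minimal expansion of $(\R,+,\cdot,0,1,<)$, arXiv:2604.03477.

\bibitem{Hr} E. Hrushovski, Strongly minimal expansions of algebraically closed fields, \emph{Israel J. Math.} 79 (1992), 129--151.

\bibitem{LS} M. C. Laskowski and C. Steinhorn, On o-minimal expansions of Archimedean ordered groups, \emph{J. Symbolic Logic} 60 (1995), 817--831.

\bibitem{LG} O. Le Gal, A generic condition implying o-minimality for restricted $C^\infty$-functions, \emph{Ann. Fac. Sci. Toulouse Math.} 19 (2010), 479--492.

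\bibitem{Mi} C. Miller, Re-examination of an old question, online note, version of February 7, 2023, \texttt{www.asc.ohio-state.edu/miller.1987/qpole.pdf}.

\bibitem{MS} C. Miller and P. Speissegger, Expansions of the real line by open sets: o-minimality and open cores, \emph{Fund. Math.} 162 (1999), 193--208.

\bibitem{Pa} A. Padgett, \emph{Sublogarithmic-transexponential series}, Ph.D. thesis, University of California, Berkeley, 2022.

\bibitem{Pu} C. Puritz, Skies, constellations and monads, in \emph{Contributions to non-standard analysis}, North-Holland, 1972.

\bibitem{SW} P. Simon and E. Walsberg, Dp and other minimalities, arXiv:1909.05399.

\bibitem{Wa} E. Walsberg, Dp-minimal expansions of $(\Z,+)$ via dense pairs via Mordell-Lang, arXiv preprint, 2020.

\bibitem{W96} A. J. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, \emph{J. Amer. Math. Soc.} 9 (1996), 1051--1094.

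\bibitem{W99} A. J. Wilkie, A theorem of the complement and some new o-minimal structures, \emph{Selecta Math. (N.S.)} 5 (1999), 397--421.

\bibitem{W05} A. J. Wilkie, Fusing o-minimal structures, \emph{J. Symbolic Logic} 70 (2005), 271--281.

\end{thebibliography}
\end{document}
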